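\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=3pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\Oan}{\mathcal O}
\newcommand{\Vt}{\widetilde V}
\newcommand{\db}{\bar\partial}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
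\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{Derivations of the Moduli Algebras of Arbitrary Hypersurface Singularities Preserve the $V$-filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Milnor algebra and the moduli algebra of a complex hypersurface singularity carry a $V$-filtration. For an isolated weighted homogeneous singularity it is the filtration by weight, and Yau's conjecture, now a theorem, says that all derivations preserve it. We remove both hypotheses. For every hypersurface germ, all derivations and all automorphisms of the two algebras preserve the $V$-filtration. More precisely, the microlocal $V$-filtration of a germ depends only on its Tjurina ideal, and increases with that ideal.
\end{abstract}

\section{Introduction}

Let $\m$ be the maximal ideal of $\Oan=\C\{x_1,\ldots,x_n\}$, and let $0\ne f\in\m$. We do not assume that the critical point of $f$ is isolated. Put
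\[
J_f=(\partial_1f,\ldots,\partial_nf),\qquad M_f=\Oan/J_f,\qquad T_f=\Oan/\bigl((f)+J_f\bigr).
\]
These are the Jacobian ideal, the Milnor algebra and the moduli (or Tjurina) algebra. In a fixed dimension, an isolated singularity can be recovered from $T_f$ \cite{MY82}.

Both algebras carry a filtration of Hodge-theoretic origin. Let $B_f=\bigoplus_{j\geq0}\Oan\,\partial_t^j\delta_f$ be the direct image of $\Oan$ under the graph embedding of $f$. Let $V$ be its decreasing Kashiwara--Malgrange filtration, indexed so that $\partial_tt-\alpha$ is nilpotent on $\gr_V^\alpha B_f$. Write a positive rational number as $\gamma=p+\alpha$, with $p\in\Z_{\geq0}$ and $0<\alpha\leq1$. Saito's microlocal $V$-filtration \cite{Sai16} consists of the ideals
\[
\Vt_f^\gamma=\Bigl\{h\in\Oan:\ h\,\partial_t^p\delta_f+\sum_{j<p}h_j\partial_t^j\delta_f\in V^\alpha B_f\ \text{ for some }h_j\in\Oan\Bigr\},
\]
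together with $\Vt_f^\gamma=\Oan$ for $\gamma\leq0$. They decrease with $\gamma$. They are the higher multiplier ideals of Schnell and Yang \cite{SY23}, and modulo $f$ they are the Hodge ideals \cite{MP20}. For $A=M_f$ or $A=T_f$, let $V^\gamma A$ be the image of $\Vt_f^\gamma$ in $A$. At an isolated critical point, $V^\bullet M_f$ is the filtration of Varchenko and of Scherk and Steenbrink whose jumps form the spectrum \cite[Proposition~1.4]{JKSY22}.

Suppose for a moment that the critical point is isolated and that $f$ is weighted homogeneous of degree $d$ for positive weights $w_i$. Then $M_f=T_f$, and by \cite[(1.5.4)]{JKSY22},
\begin{equation}\label{eq:weights}
V^\gamma M_f\ \text{ is spanned by the monomials }x^\nu\text{ with }\ \sum_iw_i(\nu_i+1)\geq\gamma d.
\end{equation}
Yau's conjecture, that $M_f$ has no nonzero derivation of negative weight, is therefore equivalent to the statement that every derivation of $M_f$ preserves $V$. The cases $n\leq3$ go back to Chen, Xu and Yau \cite{CXY95}. The full conjecture was proved by Ma \cite[Main Theorem]{Ma26a} and by Chen, Liu, Yau and Zuo \cite[Theorem~1.1]{CLYZ26}. Ma then proved Halperin's conjecture, which is the same vanishing for all positively graded Artinian complete intersections in characteristic zero \cite[Main Theorem~A]{Ma26b}.

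All these results concern graded Artinian complete intersections. In general $T_f$ is not graded, not Artinian and not a complete intersection. We show that the filtered form of Yau's conjecture needs no hypothesis on $f$.

\begin{maintheorem}
Let $f,g\in\m$ be nonzero, and let $\gamma\in\Q$.
\begin{enumerate}
\item If $J_g\subseteq(f)+J_f$, then $\Vt_g^\gamma\subseteq\Vt_f^\gamma$.
\item Let $A\in\{M_f,T_f\}$ and $A'\in\{M_g,T_g\}$. Every surjective $\C$-algebra homomorphism $A'\to A$ maps $V^\gamma A'$ into $V^\gamma A$. In particular, every isomorphism maps $V^\gamma A'$ onto $V^\gamma A$.
\item Every $\C$-linear derivation $\delta$ of $A\in\{M_f,T_f\}$ satisfies $\delta(V^\gamma A)\subseteq V^\gamma A$.
\end{enumerate}
\end{maintheorem}

By \eqref{eq:weights}, part (iii) contains the Main Theorem of \cite{Ma26a}. For an isolated singularity with nondegenerate Newton boundary, it says that derivations preserve the Newton filtration (Corollary~\ref{cor:newton}). For nonisolated weighted homogeneous singularities, derivations of negative weight do occur, so one cannot use the weights in place of $V$ (Remark~\ref{rem:nonisolated}). In part (i), the ideal $(f)+J_f$ cannot be replaced by its integral closure (Remark~\ref{rem:closure}). The theorem does not contain Halperin's conjecture, since it concerns only algebras attached to a function.

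Chen, Liu, Yau and Zuo also study inclusions $J_g\subseteq J_f$. They obtain a degree inequality for weighted homogeneous polynomials, and part (i) may be viewed as an ungraded counterpart. For isolated critical points with $J_f=J_g$, the constancy of the spectrum in $\mu$-constant families \cite{Var82} shows that the two filtrations have graded pieces of equal dimensions. Part (i) shows that the filtrations themselves coincide.

Our proof is analytic and does not use the results of \cite{Ma26a,CLYZ26,Ma26b}. For a holomorphic one-form $\theta=\sum\theta_idx_i$, we represent $h\,dx_1\wedge\cdots\wedge dx_n$ by square-integrable cocycles in a Koszul--Dolbeault complex of $\lambda\theta$, where $\lambda\geq1$. Let $I^\gamma(\theta)$ be the set of $h$ for which the cocycles can be chosen with norm $O(\lambda^{-\gamma+\eps})$ for every $\eps>0$. This set depends monotonically on the ideal $(\theta_1,\ldots,\theta_n)$, because a change of generators acts boundedly on the Koszul complex. The central result, Theorem~\ref{thm:L2}, is
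\[
I^\gamma(df)=\Vt_f^\gamma.
\]
The right side is computed on a log resolution, while the left side uses the Euclidean metric. We pass between them with Proposition~\ref{prop:compare}. It says that the least norm in a middle-degree class does not increase, up to an absolute constant, when a plurisubharmonic weight is increased and the K\"ahler metric is changed with it.

Several ingredients come from earlier work. The $L^2$ theory of $\db+\lambda\,df$, and the principle that its dependence on $\lambda$ reflects the spectrum, come from $tt^*$-geometry \cite{CV91,Fan11}. Passing to a limit of complete metrics is a device of Demailly \cite{Dem82} and Ohsawa \cite{Ohs91}. Primitive representatives are used to control the variation of $L^2$ norms in \cite{BPW22}. The complex that we use on the resolution is a graded form of one studied by Chen and Musta\c{t}\u{a} \cite{CM25}. The deeper results quoted without proof are resolution of singularities, Simpson's K\"ahler identities \cite{Sim92}, and the two theorems of Saito stated in Appendix~\ref{app:resolution}.

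Section~\ref{sec:koszul} defines $I^\gamma(\theta)$ and proves its monotonicity. Section~\ref{sec:weights} compares weights. Section~\ref{sec:L2} identifies $I^\gamma(df)$, and Section~\ref{sec:mainproof} deduces the Main Theorem. Appendix~\ref{app:duality} contains the form of Serre duality that we need, and Appendix~\ref{app:resolution} derives the formula for $\Vt_f^\gamma$ on a resolution.

\section{Koszul representatives and change of generators}\label{sec:koszul}

Fix $\gamma=p+\alpha>0$ as above. A ball means an open Euclidean ball centred at $0\in\C^n$. The degree of a form is its total degree. Put
\[
dx=dx_1\wedge\cdots\wedge dx_n,\qquad P=\C[\xi_1,\ldots,\xi_n]/(\xi_1,\ldots,\xi_n)^{p+1},\qquad \eta=\sum_i\xi_i\,dx_i.
\]
For a holomorphic one-form $\theta=\sum\theta_idx_i$, the operator
\[
D_\theta=\db+(\theta-\eta)\wedge
\]
acts on $P$-valued forms and currents, and $D_\theta^2=0$. Let $h$ and $\theta$ be holomorphic on a ball $U$. A $P$-valued current $u$ of degree $n$ is a \emph{$\theta$-representative} of $h$ on $U$ if $u-h\,dx=D_\theta v$ for some current $v$ on $U$. If $u$ is smooth, then $v$ can be chosen smooth, because forms and currents compute the same Dolbeault cohomology.

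Let $I^\gamma(\theta)$ be the set of germs $h\in\Oan$ with the following property. For every $\eps>0$ there are a ball $U$ and a constant $C$ such that, for every $\lambda\geq1$, the function $h$ has a $\lambda\theta$-representative $a_\lambda$ on $U$ with
\begin{equation}\label{eq:growth}
\|a_\lambda\|_{L^2(U)}\leq C\lambda^{-\gamma+\eps}.
\end{equation}
The norm is taken for the Euclidean metric and any fixed Hermitian norm on $P$. The ball may always be replaced by a smaller one.

\begin{lemma}\label{lem:limit}
A weak limit of $\theta$-representatives of $h$ on $U$ is a $\theta$-representative. If $h$ has a $\theta$-representative in $L^2(U)$, then it has a smooth one of no larger norm.
\end{lemma}

\begin{proof}
If $u$ is such a limit, then $u-h\,dx$ is closed and pairs to zero with every compactly supported smooth cocycle of the dual complex. It is exact by Lemma~\ref{lem:duality}.

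For the second assertion, project the representative orthogonally onto the complement of the closure of $D_\theta C_c^\infty(U)$ in $L^2(U)$. The result is a representative by the first assertion. It is killed by $D_\theta$ and by the formal adjoint of $D_\theta$. The sum of these two operators is elliptic, so the result is smooth.
\end{proof}

\begin{lemma}\label{lem:generators}
If $(\theta_1',\ldots,\theta_n')\subseteq(\theta_1,\ldots,\theta_n)$ in $\Oan$, then $I^\gamma(\theta')\subseteq I^\gamma(\theta)$.
\end{lemma}

\begin{proof}
Write $\theta_i'=\sum_jc_{ij}\theta_j$ with $c_{ij}\in\Oan$. Contraction with $dx$ identifies $\Lambda^k\Oan^n$ with $\Omega^{n-k}$. Up to a sign depending only on $k$, it identifies the Koszul differential $e_i\mapsto\lambda\theta_i-\xi_i$ with $(\lambda\theta-\eta)\wedge$. Consider the $\Oan$-algebra endomorphism of $\Lambda^\bullet\Oan^n\otimes P$ given by
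\[
e_i\longmapsto\sum_jc_{ij}e_j,\qquad \xi_i\longmapsto\sum_jc_{ij}\xi_j.
\]
It sends $\lambda\theta_i'-\xi_i$ to $\sum_jc_{ij}(\lambda\theta_j-\xi_j)$. Hence it is a map from the Koszul complex of $\lambda\theta'$ to that of $\lambda\theta$. It is holomorphic, so it extends to currents and commutes with $\db$. It fixes $h\,dx$, and therefore sends $\lambda\theta'$-representatives of $h$ to $\lambda\theta$-representatives. Finally, it is independent of $\lambda$ and bounded on $L^2$ of a small ball.
\end{proof}

We can move the parameter $\lambda$ from the operator to the forms. Give a term $a\,\xi^\nu$, where $a$ has holomorphic degree $k$, the \emph{level} $r=n-k+|\nu|$. Write $u_{[r]}$ for the part of $u$ of level $r$, and put $R_\lambda u=\sum_r\lambda^{-r}u_{[r]}$. The operators $\db$ and $\eta\wedge$ preserve the level, and $\theta\wedge$ lowers it by one. Thus
\[
R_\lambda D_\theta=D_{\lambda\theta}R_\lambda,\qquad R_\lambda(h\,dx)=h\,dx.
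\]
So $u$ is a $\theta$-representative of $h$ exactly when $R_\lambda u$ is a $\lambda\theta$-representative.

\section{Comparison of plurisubharmonic weights}\label{sec:weights}

We first show that, on primitive forms of middle degree, the $L^2$ density is stationary with respect to the metric.

\begin{lemma}\label{lem:pointwise}
There are constants $c_0,C_0>0$, depending only on $n$, with the following property. Let $\omega,\omega'$ be positive $(1,1)$-forms on the vector space $\C^n$ with $|\omega'-\omega|_\omega\leq t\leq c_0$. Let $a$ be a form of degree $n$ with values in a Hermitian vector space, and suppose that $\omega\wedge a=0$. Then
\[
|a|^2_{\omega'}\,dV_{\omega'}\leq(1+C_0t^2)\,|a|_\omega^2\,dV_\omega.
\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis of the coefficient space and separate the bidegrees. This reduces us to a scalar form of a fixed bidegree. By the Hodge--Riemann relation, there is a constant $c$, depending only on the bidegree, such that $Q(b)=c\,b\wedge\bar b$ equals $|b|^2dV$ for every metric for which $b$ is primitive. Note that $Q$ does not involve the metric.

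Write $a=a_0+a_1$, where $\omega'\wedge a_0=0$ and $a_1$ is divisible by $\omega'$. The two summands are orthogonal for $\omega'$ and for $Q$. We have
\[
\omega'\wedge a_1=\omega'\wedge a=(\omega'-\omega)\wedge a.
\]
By the hard Lefschetz theorem of linear algebra, multiplication by $\omega'$ is injective on the degree-$n$ forms divisible by $\omega'$. For small $c_0$ the two norms are uniformly comparable. Hence $|a_1|_{\omega'}\leq Ct|a|_\omega$, with $C$ depending only on $n$. It follows that
\[
|a|^2_{\omega'}dV_{\omega'}=Q(a_0)+|a_1|^2_{\omega'}dV_{\omega'}
=Q(a)-Q(a_1)+|a_1|^2_{\omega'}dV_{\omega'}.
\]
The first term is $|a|_\omega^2dV_\omega$. The other two are bounded by a constant times $t^2|a|_\omega^2dV_\omega$.
\end{proof}

Let $W$ be a complex manifold of dimension $n$, and let $(\mathcal E,\Phi)$ be a Higgs bundle on $W$ with a Hermitian metric $H$. Put
\[
D=\db+\Phi,\qquad D_H'=\partial_H+\Phi^\dagger,
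\]
where $\partial_H+\db$ is the Chern connection. For every K\"ahler metric on $W$, the formal adjoints satisfy Simpson's identities \cite[Section~1]{Sim92}
\begin{equation}\label{eq:kahler}
(D_H')^*=i[\Lambda,D],\qquad D^*=-i[\Lambda,D_H'].
\end{equation}
These hold for any $H$. The metric $H$ is \emph{harmonic} if $DD_H'+D_H'D=0$, that is, if the connection $D+D_H'$ is flat. We assume this from now on.

Call a smooth real function $\varphi$ on $W$ a \emph{complete weight} if $\omega=i\partial\db\varphi$ is a complete K\"ahler metric. Let $L^2(\varphi)$ be the space of $\mathcal E$-valued forms of degree $n$ with
\[
\|a\|_\varphi^2=\int_W|a|^2_{\omega,H}\,e^{-\varphi}\,dV_\omega<\infty.
\]
Let $B(\varphi)\subseteq L^2(\varphi)$ be the closure of the space of forms $Dv$, where $v$ is smooth, of degree $n-1$ and compactly supported in $W$.

\begin{lemma}\label{lem:primitive}
Let $\varphi$ be a complete weight. If $a\in L^2(\varphi)$ is orthogonal to $B(\varphi)$ and $Da=0$ as a current, then $\omega\wedge a=0$.
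\end{lemma}

\begin{proof}
Use the metric $He^{-\varphi}$ on $\mathcal E$. Its operator is $D'=D_H'-\partial\varphi\wedge$, so
\begin{equation}\label{eq:curvature}
i(DD'+D'D)=\omega\wedge.
\end{equation}
By \eqref{eq:kahler} and the Jacobi identity, the Laplacian of $D$ minus that of $D'$ equals $[\omega\wedge,\Lambda]$. This commutator is zero in degree $n$. Hence every compactly supported smooth form $v$ of degree $n$ satisfies
\[
\|Dv\|^2+\|D^*v\|^2=\|D'v\|^2+\|(D')^*v\|^2.
\]
The hypotheses give $Da=D^*a=0$, so $a$ is smooth. By completeness there are compactly supported functions $\chi_j$, equal to $1$ on an exhausting sequence of compact sets, with $\sup|d\chi_j|\to0$. Take $v=\chi_ja$. The left side is at most a constant times $\sup|d\chi_j|^2\|a\|_\varphi^2$, and so tends to zero. Thus $D'a=0$. Now \eqref{eq:curvature} gives $\omega\wedge a=0$.
\end{proof}

\begin{proposition}\label{prop:compare}
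Let $\varphi\leq\varphi'$ be complete weights whose metrics satisfy $K^{-1}\omega\leq\omega'\leq K\omega$ for some constant $K$. If $a\in L^2(\varphi)$ and $Da=0$, then there is $a'\in a+B(\varphi')$ with
\[
\|a'\|_{\varphi'}\leq2\|a\|_\varphi.
\]
\end{proposition}

The point is that the bound depends neither on $K$ nor on the Higgs field.

\begin{proof}
For a large integer $N$, put $\varphi_j=\varphi+(j/N)(\varphi'-\varphi)$, where $0\leq j\leq N$. These are increasing complete weights. Their metrics satisfy $|\omega_{j+1}-\omega_j|_{\omega_j}\leq K_1/N$, where $K_1$ depends only on $K$ and $n$. The inclusion $L^2(\varphi_j)\subseteq L^2(\varphi_{j+1})$ is continuous, so $B(\varphi_j)\subseteq B(\varphi_{j+1})$.

Start with $a_0=a$. Given a closed form $a_j\in L^2(\varphi_j)$, let $a_{j+1}$ be its projection onto the orthogonal complement of $B(\varphi_j)$ in $L^2(\varphi_j)$. It is closed, and $\omega_j\wedge a_{j+1}=0$ by Lemma~\ref{lem:primitive}. Lemma~\ref{lem:pointwise} and the inequality $e^{-\varphi_{j+1}}\leq e^{-\varphi_j}$ give
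\[
\|a_{j+1}\|^2_{\varphi_{j+1}}\leq\Bigl(1+\frac{C_0K_1^2}{N^2}\Bigr)\|a_{j+1}\|^2_{\varphi_j}\leq\Bigl(1+\frac{C_0K_1^2}{N^2}\Bigr)\|a_j\|^2_{\varphi_j}.
\]
Moreover $a_N-a\in B(\varphi')$. Since $(1+C_0K_1^2/N^2)^N\to1$, we can take $a'=a_N$ for large $N$.
\end{proof}

The next lemma allows us to apply this to the complex of Section~\ref{sec:koszul}.

\begin{lemma}\label{lem:harmonic}
The trivial bundle with fibre $P$ over the unit ball has a smooth Hermitian metric $H$ which is harmonic for the Higgs field $\lambda\,df-\eta$, for every real $\lambda$ and every locally defined holomorphic function $f$.
\end{lemma}

\begin{proof}
Give $\C^{n+1}$, with basis $v_0,\ldots,v_n$, the Hermitian form $|z_0|^2-\sum_{i\geq1}|z_i|^2$. For $|x|<1$, the line $\ell$ spanned by $e_0=v_0+\sum x_iv_i$ is positive. The decomposition $\ell\oplus\ell^\perp$ is a polarized complex variation of Hodge structure. Its Hodge metric is harmonic for the associated Higgs bundle $\ell\oplus\C^{n+1}/\ell$; see \cite[Section~4]{Sim92}. This bundle has the holomorphic frame formed by $e_0$ and the classes $e_i$ of $v_i$, $i\geq1$. The Higgs field sends $e_0$ to $\sum e_i\,dx_i$ and kills the other $e_i$.

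The $p$th symmetric power is again harmonic. Identify it with $P$ by
\[
\xi^\nu\longmapsto\frac{(-1)^{|\nu|}}{(p-|\nu|)!}\,e_0^{p-|\nu|}e_1^{\nu_1}\cdots e_n^{\nu_n}.
\]
Its Higgs field then becomes $-\eta$. Adding $\lambda\,df$ to the Higgs field adds the closed scalar form $\lambda(df+d\bar f)$ to the connection, which therefore stays flat.
\end{proof}

\section{An \texorpdfstring{$L^2$}{L2} description of the microlocal \texorpdfstring{$V$}{V}-filtration}\label{sec:L2}

\begin{theorem}\label{thm:L2}
For every nonzero $f\in\m$ and every rational $\gamma>0$, we have $I^\gamma(df)=\Vt_f^\gamma$.
\end{theorem}

The two inclusions are Propositions~\ref{prop:upper} and~\ref{prop:lower}. We first fix notation. Choose a ball $X$ of radius less than one such that, on a neighbourhood of $\overline X$, we have $|f|\leq1/2$ and all critical points of $f$ lie in $Z=\{f=0\}$. After shrinking $X$, there is a log resolution $\pi$ of $Z$ over a neighbourhood of $\overline X$ which is a finite composition of blow-ups with smooth centres lying over $Z$. Put $Y=\pi^{-1}(X)$ and identify $Y\setminus\pi^{-1}(Z)$ with $X\setminus Z$. We omit $\pi^*$ from functions and forms. Let $\Delta$ be the divisor of $f$ on $Y$, and let $E=\Delta_{\mathrm{red}}$. The form $df/f$ is a nowhere vanishing section of $\Omega_Y^1(\log E)$.

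Write $D=D_{df}$. Define three complexes of vector bundles with differential $(df-\eta)\wedge$:
\begin{gather*}
\cK^k=\bigoplus_\nu\Omega_X^k\,\xi^\nu,\qquad
\cL^k=\bigoplus_\nu\Omega_Y^k(\log E)\,\xi^\nu,\\
\cC^k=\bigoplus_\nu\Omega_Y^k(\log E)\bigl(-\lceil(\gamma-r)\Delta\rceil\bigr)\,\xi^\nu.
\end{gather*}
In each case the sum is over those $\nu$ for which the level $r=n-k+|\nu|$ is at most $p$. Then $\gamma-r\geq\alpha>0$, so $\cC\subseteq\cL$. Also $\cC^k\subseteq\Omega_Y^k\otimes P$, because $\Omega_Y^k(\log E)(-E)\subseteq\Omega_Y^k$.

Filter $\cK$ by level. The graded pieces are the homogeneous parts of the Koszul complex of $\xi_1,\ldots,\xi_n$, and those of positive level are exact. Hence $\cK$ has cohomology only in degree $n$, and the substitution $\xi_i\mapsto\partial_if$ identifies it with $\Omega_X^n$. The three complexes agree outside $Z$. For every ball $U\subseteq X$, restriction therefore gives a map
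\begin{equation}\label{eq:restriction}
\mathbb H^n(\pi^{-1}U,\cC)\longrightarrow\Gamma(U\setminus Z,\Omega_X^n),
\end{equation}
which factors through $\mathbb H^n(\pi^{-1}U,\cL)$. By Proposition~\ref{prop:birational}, its image is $\Gamma(U,\Vt_f^\gamma)\,dx$. Here $\Vt_f^\gamma$ also denotes the coherent ideal sheaf given by the same definition.

Fix a smooth Hermitian metric on $T_Y(-\log E)$, defined up to the boundary of $Y$. It gives a norm $|\cdot|_{\log}$ on forms on $Y\setminus E$. Smooth forms on $Y$ are locally bounded in this norm, and so are $df/f$ and $d\bar f/\bar f$. Fix a smooth function $\chi\colon\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_\lambda=\chi(\lambda|f|)$. Then $\db\chi_\lambda$ is supported in $\{1\leq\lambda|f|\leq2\}$, and $|\db\chi_\lambda|_{\log}$ is bounded independently of $\lambda$. Below, $C$ denotes constants independent of $\lambda$.

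\begin{lemma}\label{lem:poincare}
There are smooth functions $\psi_-,\psi_+$ on $X\setminus Z$ with
\[
2\log|f|\leq\psi_-\leq0\leq\psi_+\leq-2\log|f|,
\]
such that $i\partial\db\psi_-=i\partial\db\psi_+$ is a K\"ahler metric $\omega_E$ of Poincar\'e type along $E$, uniformly up to the boundary of $Y$.
\end{lemma}

Poincar\'e type means that, in local coordinates with $E=\{y_1\cdots y_m=0\}$, the metric is comparable to
\[
\sum_{j\leq m}\frac{i\,dy_j\wedge d\bar y_j}{|y_j|^2(\log|y_j|)^2}+\sum_{j>m}i\,dy_j\wedge d\bar y_j.
\]

\begin{proof}
There is an effective divisor $G$ supported on $E$ such that $\Oan_Y(-G)$ is relatively ample. Let $s_G$ and $s_j$ be the canonical sections of $\Oan_Y(G)$ and of the bundles $\Oan_Y(E_j)$, where $E_j$ runs over the components of $E$. For a suitable metric and large $c$, the form $i\partial\db(c|x|^2+\log|s_G|^2)$ extends to a K\"ahler form near $\pi^{-1}(\overline X)$. If the metrics on $\Oan_Y(E_j)$ are scaled so that all $|s_j|$ are small, then
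\[
\psi=c|x|^2+\log|s_G|^2-\sum_j\log\bigl(-\log|s_j|^2\bigr)
\]
is the potential of a metric of Poincar\'e type; this is the construction of Carlson and Griffiths \cite{CG72}. We have $|\psi|\leq C|\log|f||$. Multiply $\psi$ by a small positive constant so that $|\psi|\leq-\log|f|$, and put $\psi_\pm=\psi\mp\log|f|$. The function $\log|f|$ is pluriharmonic outside $Z$.
\end{proof}

Let $U\subseteq X$ be a ball of radius $R$, and put $U^\circ=U\setminus Z$. Define
\[
\varphi_0=-2n\log(1-|x|^2/R^2),\qquad \varphi_s^\pm=\varphi_0+s\psi_\pm,\qquad \omega_s=i\partial\db\varphi_0+s\omega_E\qquad(0\leq s\leq1).
\]
The metric $\omega_0$ is complete on $U$. It lies between a constant multiple of the Euclidean metric and $C(1-|x|^2/R^2)^{-2}$ times that metric. For $s>0$, the functions $\varphi_s^\pm$ are complete weights on $U^\circ$ with metric $\omega_s$, and any two of these metrics are comparable. We apply Section~\ref{sec:weights} to $W=U^\circ$, the operator $D_{\lambda df}$ and the metric $H$ of Lemma~\ref{lem:harmonic}. This metric is independent of $\lambda$ and comparable on $X$ to a constant one.

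Put $d\mu=e^{-\varphi_0}dV_{\omega_1}$. Since $e^{-\varphi_0}=(1-|x|^2/R^2)^{2n}$, we have $d\mu\leq C\,dV_{\omega_E}$. So $\mu$ is a finite measure. In the same way, $e^{-\varphi_0}dV_{\omega_0}$ is bounded by a multiple of Lebesgue measure. For $0\leq s\leq1$ we have
\[
e^{-\varphi_0}dV_{\omega_s}\leq d\mu,\qquad |a|_{\omega_s}\leq|a|_{\omega_0}.
\]
For $s>0$ and $a$ of degree $n$ we also have $|a|_{\omega_s}\leq C_s|\log|f||^n|a|_{\log}$. Since $e^{-s\psi_-}$ and $e^{s\psi_+}$ are at most $|f|^{-2s}$, we obtain two estimates. If $0<s<c$ and $|a|_{\log}\leq|f|^c$, then
\begin{equation}\label{eq:integrable}
\|a\|_{\varphi_s^-}\leq C,\qquad\int_{S\setminus Z}|a|_{\omega_s}^2\,e^{\varphi_s^+}\,dV_{\omega_s}\leq C,
\end{equation}
for every compact set $S\subset U$. The constant depends on $s$, $c$, $U$ and $S$, but not on $a$.

\begin{proposition}\label{prop:upper}
We have $\Vt_f^\gamma\subseteq I^\gamma(df)$.
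\end{proposition}

\begin{proof}
Let $h\in\Vt_f^\gamma$ and $0<\eps\leq\alpha$. Choose balls $U\Subset U'\subseteq X$ such that $h\in\Gamma(U',\Vt_f^\gamma)$. There is a smooth cocycle $u$ of degree $n$ in the Dolbeault complex of $\cC$ on $\pi^{-1}U'$ whose image under \eqref{eq:restriction} is $h\,dx$. It is a smooth $P$-valued form. Its direct image is a closed current in the Dolbeault complex of $\cK$. The class of this current in $\mathbb H^n(U',\cK)=\Gamma(U',\Omega_X^n)$ equals $h\,dx$ outside $Z$, and hence everywhere. So $u$, regarded as a current by integration over $U^\circ$, is a $df$-representative of $h$ on $U$. On $U^\circ$ we have
\begin{equation}\label{eq:ubound}
|u_{[r]}|_{\log}\leq C|f|^{\gamma-r}\quad(r\leq p),\qquad u_{[r]}=0\quad(r>p).
\end{equation}

We next concentrate $u$ near $Z$. By a partition of unity, choose a smooth section $v$ of $T_Y(-\log E)$ with $\iota_v(df/f)=1$. Put $\kappa=f^{-1}\iota_v$. Outside $E$,
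\[
D\kappa+\kappa D=1+N,\qquad N=f^{-1}\bigl([\db,\iota_v]-\eta(v)\bigr),
\]
where the bracket is the graded commutator. The operator $N$ has order zero and commutes with $D$. Both $\kappa$ and $N$ raise the level by exactly one, so $N$ is nilpotent. Both $f\kappa$ and $fN$ are bounded on $U^\circ$ for $|\cdot|_{\log}$. Hence $w=\kappa(1+N)^{-1}u$ satisfies
\begin{equation}\label{eq:wbound}
Dw=u,\qquad|w_{[r]}|_{\log}\leq C|f|^{\gamma-r}\quad\text{for all }r.
\end{equation}
The form $(1-\chi_\lambda)w$ vanishes near $Z$ and is smooth on $U$. Therefore
\[
u_\lambda=u-D\bigl((1-\chi_\lambda)w\bigr)=\chi_\lambda u+\db\chi_\lambda\wedge w
\]
is another $df$-representative of $h$. On the support of $\chi_\lambda$ we have $\lambda|f|\leq2$, and $\gamma-r\geq\eps$ for $r\leq p$. On the support of $\db\chi_\lambda$ we have $1\leq\lambda|f|\leq2$. Since $\lambda^{-r}|f|^{\gamma-r}=\lambda^{-\gamma}(\lambda|f|)^{\gamma-r}$, the bounds \eqref{eq:ubound} and \eqref{eq:wbound} give
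\[
|R_\lambda u_\lambda|_{\log}\leq C\lambda^{-\gamma+\eps}|f|^\eps.
\]
Put $s_0=\eps/2$. By \eqref{eq:integrable}, $\|R_\lambda u_\lambda\|_{\varphi_{s_0}^-}\leq C\lambda^{-\gamma+\eps}$.

Now fix $\lambda$, and let $0<s<s_0$. Since $\psi_-\leq0$, we have $\varphi_{s_0}^-\leq\varphi_s^-$. Proposition~\ref{prop:compare} gives
\begin{equation}\label{eq:as}
a^s\in R_\lambda u_\lambda+B(\varphi_s^-),\qquad\|a^s\|_{\varphi_s^-}\leq2C\lambda^{-\gamma+\eps}.
\end{equation}
We will let $s$ tend to zero. Let $\sigma$ be a smooth $P^*$-valued form of degree $n$ with compact support in $U$. On its support, $|\sigma|_{\omega_s}$ is bounded independently of $s$, and $e^{\varphi_s^-}dV_{\omega_s}\leq e^{2\varphi_0}d\mu$. For every Borel set $S\subseteq U^\circ$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:tight}
\Bigl|\int_Sa\wedge\sigma\Bigr|\leq C_\sigma\,\mu(S)^{1/2}\,\|a\|_{\varphi_s^-},
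\end{equation}
with $C_\sigma$ independent of $s$. Taking $S=U^\circ$, we see that elements of $L^2(\varphi_s^-)$ define currents on $U$, and that convergence in norm implies weak convergence of these currents. By \eqref{eq:as} and Lemma~\ref{lem:limit}, each $a^s$ is a $\lambda\,df$-representative of $h$ on $U$.

On compact subsets of $U^\circ$, the pair $(\varphi_s^-,\omega_s)$ converges uniformly to $(\varphi_0,\omega_0)$. Hence, along a sequence $s\to0$, the forms $a^s$ converge weakly in $L^2_{\mathrm{loc}}(U^\circ)$ to a form $a_\lambda$ with
\[
\int_{U^\circ}|a_\lambda|^2_{\omega_0}e^{-\varphi_0}dV_{\omega_0}\leq\bigl(2C\lambda^{-\gamma+\eps}\bigr)^2.
\]
In particular $a_\lambda\in L^2_{\mathrm{loc}}(U)$. Apply \eqref{eq:tight} to $S=\{0<|f|<t\}$. Its measure tends to zero with $t$, so the convergence holds for currents on all of $U$. By Lemma~\ref{lem:limit}, $a_\lambda$ is a $\lambda\,df$-representative of $h$. On the ball of radius $R/2$, the function $\varphi_0$ is bounded and $\omega_0$ is comparable to the Euclidean metric. This proves \eqref{eq:growth} on that ball.
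\end{proof}

For the other inclusion we use the dual complex. It consists of $P^*$-valued forms, paired with $P$-valued forms by $\int u\wedge\sigma$. Its differential is $D^\vee=\db-(df-\eta^{\mathsf T})\wedge$. Give a term of holomorphic degree $k$, with coefficient dual to $\xi^\nu$, the level $k+|\nu|$. Only terms of equal level pair nontrivially. The part $df\wedge$ of $D^\vee$ raises the level by one, and the other parts preserve it. Define $R_\lambda$ by the same formula as before, so that $\int u\wedge\sigma=\int R_\lambda u\wedge R_\lambda^{-1}\sigma$.

Let $b$ be a positive integer with $b\alpha\in\Z$. Let $e$ be the largest multiplicity in $\Delta$, and put $\beta=1/(be)$.

\begin{lemma}\label{lem:test}
Let $h$ be holomorphic on a ball $U\subseteq X$, with germ $h\notin\Vt_f^\gamma$. There is a smooth $P^*$-valued form $\sigma$ of degree $n$, compactly supported in $\pi^{-1}U$, such that
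\[
D^\vee\sigma=0,\qquad\int h\,dx\wedge\sigma\ne0.
\]
Moreover, for every $\lambda\geq1$ there is a smooth form $\rho_\lambda$, compactly supported in $U^\circ\cap\pi(\operatorname{supp}\rho)$ for a form $\rho$ with compact support independent of $\lambda$, such that $\sigma_\lambda=\sigma-D^\vee\rho_\lambda$ satisfies
\begin{equation}\label{eq:test}
|R_\lambda^{-1}\sigma_\lambda|_{\log}\leq C\lambda^{\gamma-\beta/2}|f|^{\beta/2}.
\end{equation}
\end{lemma}

\begin{proof}
The form $h\,dx$ is a cocycle of $\cL$. Its class does not come from $\mathbb H^n(\pi^{-1}U,\cC)$, because $h\,dx$ is not in the image of \eqref{eq:restriction}. So $(0,h\,dx)$ has a nonzero class in the cone of $\cC\to\cL$. We apply Lemma~\ref{lem:duality} to this cone.

In level $r\leq p$, the Serre duals of the terms of $\cL$ and $\cC$ are sums of copies of
\[
\Omega_Y^k(\log E)(-E)\qquad\text{and}\qquad\Omega_Y^k(\log E)\bigl(\lceil(\gamma-r)\Delta\rceil-E\bigr),
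\]
respectively. In both dual complexes, the differential is $D^\vee$ followed by omission of level $p+1$. We obtain compactly supported smooth elements $\sigma'$ of degree $n$ and $\rho$ of degree $n-1$ in the Dolbeault complexes of the first and second dual. They satisfy $\int h\,dx\wedge\sigma'\ne0$. After changing the sign of $\rho$ if necessary, the cocycle condition gives $\sigma'=\sum_{r\leq p}(D^\vee\rho)_{[r]}$.

Outside $E$, put
\[
\sigma=D^\vee\rho=\sigma'-df\wedge\rho_{[p]}.
\]
The last term has level $p+1$. Its coefficients are smooth sections of the bundles
\[
\Omega_Y^k(\log E)\bigl(\lceil\alpha\Delta\rceil-\Delta-E\bigr)\subseteq\Omega_Y^k,
\]
where the inclusion holds because $\alpha\leq1$. So $\sigma$ extends to a smooth closed form on $\pi^{-1}U$. As $h\,dx$ has level zero, $\int h\,dx\wedge\sigma=\int h\,dx\wedge\sigma'\ne0$.

If $m$ is a multiplicity in $\Delta$, then $\beta m\leq1/b\leq1$ and
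\[
\lceil(\gamma-r)m\rceil-1\leq(\gamma-r)m-1/b\leq(\gamma-r-\beta)m.
\]
For $r\leq p$, it follows that
\[
|\rho_{[r]}|_{\log}\leq C|f|^{\beta+r-\gamma},\qquad|\sigma_{[r]}|_{\log}\leq C|f|^\beta,\qquad|\sigma_{[p+1]}|_{\log}\leq C|f|^{\beta+p+1-\gamma}.
\]
Take $\rho_\lambda=(1-\chi_\lambda)\rho$. Then $\sigma_\lambda=\chi_\lambda\sigma+\db\chi_\lambda\wedge\rho$ is supported in $\{\lambda|f|\leq2\}$. We claim that
\[
|R_\lambda^{-1}\sigma_\lambda|_{\log}\leq C\lambda^\gamma|f|^\beta.
\]
For $\chi_\lambda\sigma_{[r]}$ with $r\leq p$, this follows from $\lambda^r\leq\lambda^\gamma$. For $\chi_\lambda\sigma_{[p+1]}$, use $p+1-\gamma\geq0$ and $\lambda|f|\leq2$. For $\db\chi_\lambda\wedge\rho$, use $1\leq\lambda|f|\leq2$. This proves the claim. Since $|f|^{\beta/2}\leq(2/\lambda)^{\beta/2}$ on the support, \eqref{eq:test} follows.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $I^\gamma(df)\subseteq\Vt_f^\gamma$.
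\end{proposition}

\begin{proof}
Suppose that $h\in I^\gamma(df)$ and $h\notin\Vt_f^\gamma$. Take $\eps=\beta/4$. Choose $\lambda\,df$-representatives $a_\lambda$ satisfying \eqref{eq:growth} on a ball $U'\subseteq X$. By Lemma~\ref{lem:limit}, we may assume that they are smooth. Fix a ball $U\Subset U'$, and take $\sigma$ and $\sigma_\lambda$ from Lemma~\ref{lem:test}. The supports of all $\sigma_\lambda$ lie over one compact subset of $U$.

The form $R_\lambda^{-1}a_\lambda-h\,dx$ is $D$ of a smooth form. Pull it back to $\pi^{-1}U$ and apply Stokes' theorem. Then apply Stokes' theorem on $U^\circ$ to $\sigma-\sigma_\lambda=D^\vee\rho_\lambda$. This gives
\begin{equation}\label{eq:pairing}
\int h\,dx\wedge\sigma=\int R_\lambda^{-1}a_\lambda\wedge\sigma=\int R_\lambda^{-1}a_\lambda\wedge\sigma_\lambda=\ell_\lambda(a_\lambda),
\end{equation}
where $\ell_\lambda(a)=\int_{U^\circ}a\wedge R_\lambda^{-1}\sigma_\lambda$.

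Put $s_1=\beta/4$. By \eqref{eq:test}, the second estimate in \eqref{eq:integrable} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:functional}
|\ell_\lambda(a)|\leq C\lambda^{\gamma-\beta/2}\,\|a\|_{\varphi_{s_1}^+}.
\end{equation}
Since $D^\vee\sigma_\lambda=0$, the functional $\ell_\lambda$ kills $D_{\lambda df}v$ for every smooth $v$ compactly supported in $U^\circ$. By continuity it kills $B(\varphi_{s_1}^+)$.

Fix $\lambda$. The form $a_\lambda$ is bounded on $U$, and $\psi_+\geq0$. So the integrand of $\|a_\lambda\|^2_{\varphi_s^+}$ is bounded by a multiple of $d\mu$ that is independent of $s$. By dominated convergence,
\[
\lim_{s\to0}\|a_\lambda\|^2_{\varphi_s^+}=\int_U|a_\lambda|_{\omega_0}^2e^{-\varphi_0}dV_{\omega_0}\leq C\|a_\lambda\|^2_{L^2(U)}.
\]
We can therefore choose $s=s(\lambda)\in(0,s_1)$ with $\|a_\lambda\|_{\varphi_s^+}\leq C\lambda^{-\gamma+\eps}$. We have $\varphi_s^+\leq\varphi_{s_1}^+$. Proposition~\ref{prop:compare} gives
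\[
a_\lambda'\in a_\lambda+B(\varphi_{s_1}^+),\qquad\|a_\lambda'\|_{\varphi_{s_1}^+}\leq2C\lambda^{-\gamma+\eps}.
\]
Now \eqref{eq:pairing} and \eqref{eq:functional} give
\[
\Bigl|\int h\,dx\wedge\sigma\Bigr|=|\ell_\lambda(a_\lambda')|\leq C\lambda^{\eps-\beta/2}=C\lambda^{-\beta/4}.
\]
The left side is positive and independent of $\lambda$. This is impossible for large $\lambda$.
\end{proof}

\section{Proof of the main theorem}\label{sec:mainproof}

We use three standard properties of the ideals $\Vt_f^\gamma$; see \cite{SY23} and \cite[Section~10]{CDM24}. They are compatible with changes of coordinates. They do not change when $f$ is multiplied by a unit. If $f$ is regarded as a function of one more variable $y$, then its ideals are $\Vt_f^\gamma\,\C\{x,y\}$.

\begin{proof}[Proof of the Main Theorem]
There is nothing to prove for $\gamma\leq0$, so let $\gamma>0$.

(i) If $J_g\subseteq J_f$, then Theorem~\ref{thm:L2} and Lemma~\ref{lem:generators} give
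\[
\Vt_g^\gamma=I^\gamma(dg)\subseteq I^\gamma(df)=\Vt_f^\gamma.
\]
Now assume only $J_g\subseteq(f)+J_f$. Consider $F(x,y)=(1+y)f(x)$ and $G(x,y)=g(x)$. Then
\[
J_G=J_g\,\C\{x,y\}\subseteq\bigl((f)+J_f\bigr)\C\{x,y\}=J_F.
\]
The case already proved, in $n+1$ variables, gives
\[
\Vt_g^\gamma\,\C\{x,y\}=\Vt_G^\gamma\subseteq\Vt_F^\gamma=\Vt_f^\gamma\,\C\{x,y\}.
\]
Set $y=0$ to obtain the assertion.

In the rest of the proof, write $A=\Oan/\mathfrak a$. We may assume $A\ne0$, so $J_f\subseteq\mathfrak a\subseteq(f)+J_f$ and $\mathfrak a\subseteq\m$.

(ii) Let $\phi\colon A'\to A$ be surjective. Choose $y_i\in\m$ representing $\phi(x_i)$. The classes of the $y_i$ span $\m/(\m^2+\mathfrak a)$. After adding elements of $\mathfrak a$, we may assume that they form a basis of $\m/\m^2$. The substitution $x_i\mapsto y_i$ is then an automorphism $\tilde\phi$ of $\Oan$. It lifts $\phi$ on polynomials, and hence on $\Oan$ by Krull's intersection theorem. Thus
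\[
J_{\tilde\phi(g)}=\tilde\phi(J_g)\subseteq\mathfrak a\subseteq(f)+J_f.
\]
By (i), $\tilde\phi(\Vt_g^\gamma)=\Vt_{\tilde\phi(g)}^\gamma\subseteq\Vt_f^\gamma$. For an isomorphism, apply this also to the inverse.

(iii) Choose $h_i\in\Oan$ representing $\delta(x_i)$, and put $\vartheta=\sum h_i\partial_i$. The derivations $\Oan\to A$ induced by $\vartheta$ and $\delta$ agree on polynomials, and both send $\m^{k+1}$ into $\m^kA$. By Krull's theorem they are equal. In particular $\vartheta(\mathfrak a)\subseteq\mathfrak a$.

Let $\Psi_t$ be the local flow of $\vartheta$. It need not fix the origin. If $q$ is a column of generators of $\mathfrak a$, then $\vartheta q=Bq$ for a holomorphic matrix $B$. Solving the linear differential equation for $q\circ\Psi_t$ gives $q\circ\Psi_t=B_tq$, with $B_t$ holomorphic and invertible near $0$ for small $t$. So $\Psi_t$ preserves the ideal sheaf generated by $q$. In particular, $\Psi_t(0)$ is a critical point of $f$ near $0$, and $f$ vanishes there. The germ $f_t=f\circ\Psi_t$ is therefore a nonzero element of $\m$, and
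\[
J_{f_t}=\Psi_t^*J_f\subseteq\mathfrak a\subseteq(f)+J_f.
\]
Let $h\in\Vt_f^\gamma$. It extends to a section of the corresponding ideal sheaf near $0$. For small $t$, part (i) gives $h\circ\Psi_t\in\Vt_{f_t}^\gamma\subseteq\Vt_f^\gamma$. Differentiate at $t=0$ in the finite-dimensional space $\Oan/\m^k$. This gives $\vartheta h\in\Vt_f^\gamma+\m^k$ for every $k$. Hence $\vartheta h\in\Vt_f^\gamma$.
\end{proof}

\begin{corollary}\label{cor:newton}
Suppose that $f$ has an isolated critical point.
\begin{enumerate}
\item If $f$ is weighted homogeneous with positive weights, then $M_f$ has no nonzero derivation of negative degree, and every automorphism of $M_f$ preserves the decreasing filtration by weight.
\item If $f$ has nondegenerate Newton boundary, with Newton polyhedron $\Gamma_+$, then every derivation and every automorphism of $M_f$ or $T_f$ preserves the ideals generated by
\[
\{x^\nu:\nu+(1,\ldots,1)\in\gamma\,\Gamma_+\},\qquad\gamma\in\Q_{>0}.
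\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), use \eqref{eq:weights}. A homogeneous derivation of negative degree that preserves this filtration kills every homogeneous element. For (ii), the displayed monomials generate $V^\gamma M_f$ by the theorem of Saito and of Varchenko and Khovanskii; see \cite[(1.7.4)]{JKSY22}.
\end{proof}

\begin{remark}\label{rem:nonisolated}
The polynomial $f=x(xz-y^2)$ is weighted homogeneous for the weights $(1,2,3)$, and its singularity is not isolated. The vector field $x\partial_y+2y\partial_z$ kills $f$, so it preserves $J_f$. It induces a derivation of $M_f=T_f$ of degree $-1$, which is nonzero because $J_f\subseteq\m^2$. Thus the original form of Yau's conjecture fails here, while the filtered form holds.
\end{remark}

\begin{remark}\label{rem:closure}
Let $f$ be homogeneous of degree $d\geq3$ with an isolated critical point. Then $J_f$ has integral closure $\m^{d-1}$. On the other hand, $\Vt_f^{1+n/d}=J_f+\m^d$ by Saito's formula \cite[Section~2.2]{Sai16}. The part of degree $d-1$ of this ideal generates $J_f$. So for two such polynomials of the same degree, the converse of part (i) of the Main Theorem holds. The pair $x^3+y^3$, $x^2y+xy^2$ shows that equality of the integral closures does not give an inclusion of the filtrations.
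\end{remark}

\appendix

\section{Duality over a ball}\label{app:duality}

\begin{lemma}\label{lem:duality}
Let $\pi\colon W\to U$ be a proper holomorphic map from a complex manifold of dimension $n$ to a ball. Let $\mathcal G$ be a bounded complex of holomorphic vector bundles on $W$, with $\Oan_W$-linear differential. Let $u$ be a closed current in the Dolbeault complex of $\mathcal G$ whose class in $\mathbb H^m(W,\mathcal G)$ is nonzero. Then $u$ pairs nontrivially with a compactly supported smooth cocycle in the Dolbeault complex of $\mathcal G^*\otimes\Omega_W^n$.
\end{lemma}

\begin{proof}
Smooth forms and currents give fine resolutions. They compute the same cohomology, with or without compact supports. So we may assume that $u$ is smooth, and it is enough to find a compactly supported closed current that pairs nontrivially with it.

The direct images $R^j\pi_*\mathcal G$ are coherent by Grauert's theorem. Put $\mathcal H=R^m\pi_*\mathcal G$. Cartan's Theorem~B gives $\mathbb H^m(W,\mathcal G)=\Gamma(U,\mathcal H)$. By Krull's theorem, there are $z\in U$ and $k\geq1$ such that $u$ has nonzero image in the finite-dimensional space $\mathcal H_z/\m_z^k\mathcal H_z$.

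Let $\mathcal Z$ be the Fr\'echet space of smooth cocycles of degree $m$, and let $\mathcal N\subseteq\mathcal Z$ be the kernel of the map to $\mathcal H_z/\m_z^k\mathcal H_z$. By Theorem~B again, $\mathcal N$ is the sum of the space of coboundaries and the spaces $(x-z)^\nu\mathcal Z$ with $|\nu|=k$. It is therefore the image of a continuous linear map of Fr\'echet spaces. It has finite codimension, so it is closed by the open mapping theorem. The Hahn--Banach theorem gives a continuous functional on all smooth elements of degree $m$ that vanishes on $\mathcal N$ but not on $u$. This is a compactly supported current. It is closed because it vanishes on coboundaries.
\end{proof}

\section{The \texorpdfstring{$V$}{V}-filtration on a log resolution}\label{app:resolution}

We use the notation of Section~\ref{sec:L2} and write $\tilde f=f\circ\pi$. Let $F_jB_f=\bigoplus_{k\leq j}\Oan_X\partial_t^k\delta_f$, and let $\tau$ be the class of $-\partial_t$. By definition,
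\[
\gr^FV^\alpha B_f=\bigoplus_{j\geq0}\Vt_f^{\alpha+j}\,\tau^j.
\]
This is a graded module over $\Sym T_X=\Oan_X[\xi]$, on which $\xi_i$ acts as $\tau\,\partial_if$. We need two results of Saito. Both hold on complex manifolds.

The first is the normal crossing formula \cite[Proposition~3.5]{Sai90}; see also \cite[Section~4]{CM25}. For $0<\alpha\leq1$ and $j\geq0$,
\begin{equation}\label{eq:snc}
F_jV^\alpha B_{\tilde f}=F_j\mathcal D_Y\cdot\Oan_Y\bigl(E-\lceil\alpha\Delta\rceil\bigr)\,\delta_{\tilde f}.
\end{equation}

The second is the direct image theorem \cite[Proposition~3.3.17 and Th\'eor\`eme~5.3.1]{Sai88}. The direct image of $(B_{\tilde f};F,V)$ under the projective morphism $\pi\times\mathrm{id}_\C$ is bistrict. Its cohomology modules underlie polarizable Hodge modules, and $V$ induces their Kashiwara--Malgrange filtrations.

In our situation, the cohomology module in degree zero is the direct sum of $B_f$ and a module supported in $\{t=0\}$. The other cohomology modules are supported in $\{t=0\}$. On a module with such support, $V^\alpha=0$ for $\alpha>0$. This is the argument used for nearby cycles in \cite[Section~2]{CM25}. Taking $V^\alpha$ and then $\gr^F$ gives
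\begin{equation}\label{eq:direct}
R\pi_*\Bigl(\bigl(\Omega_Y^n\otimes\gr^FV^\alpha B_{\tilde f}\bigr)\otimes^{L}_{\Sym T_Y}\pi^*\Sym T_X\Bigr)\simeq\Omega_X^n\otimes\gr^FV^\alpha B_f.
\end{equation}
Outside $Z$ this isomorphism is the identity.

\begin{proposition}\label{prop:birational}
For every ball $U\subseteq X$, the image of the map \eqref{eq:restriction} is $\Gamma(U,\Vt_f^\gamma)\,dx$.
\end{proposition}

\begin{proof}
By \eqref{eq:snc}, the module $\gr^FV^\alpha B_{\tilde f}$ is the tensor product of $\Oan_Y(E-\lceil\alpha\Delta\rceil)$ with the subalgebra $\mathcal R\subseteq\Oan_Y[\tau]$ generated by $\tau J_{\tilde f}$. We resolve $\mathcal R$ over $\Sym T_Y$.

Let $z$ be a variable of degree one, and let $\eta_Y\in\Omega_Y^1\otimes T_Y$ be the tautological element. Consider the Koszul complex
\begin{equation}\label{eq:koszul}
\Bigl(\Omega_Y^\bullet(\log E)\otimes(\Sym T_Y)[z],\ \bigl(z\,d\tilde f/\tilde f-\eta_Y\bigr)\wedge\Bigr).
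\end{equation}
Near a point of $E$, choose coordinates with $\tilde f=y_1^{a_1}\cdots y_m^{a_m}$, and write $\Sym T_Y=\Oan_Y[\zeta]$. Then \eqref{eq:koszul} is the Koszul complex of the $n$ elements
\[
a_jz-y_j\zeta_j\quad(j\leq m),\qquad-\zeta_j\quad(j>m).
\]
Their zero set has dimension $n+1$ outside $\{\tilde f=0\}$. It meets $\{\tilde f=0\}$ in the set where moreover $z=0$ and all $y_j\zeta_j=0$, which has dimension $n$. So these elements form a regular sequence. The quotient is Cohen--Macaulay, and $\tilde f$ is a nonzerodivisor on it. After inverting $\tilde f$, the substitution $\zeta_j\mapsto\tau\,\partial\tilde f/\partial y_j$, $z\mapsto\tau\tilde f$ identifies the quotient with $\Oan_Y[1/\tilde f][\tau]$. Hence the quotient itself is isomorphic to its image, which is $\mathcal R$. Outside $E$ the same conclusion is immediate, because $d\tilde f$ does not vanish there.

Since $\Omega_Y^n(\log E)=\Omega_Y^n(E)$, the complex \eqref{eq:koszul} twisted by $-\lceil\alpha\Delta\rceil$ and shifted by $n$ is a flat resolution of $\Omega_Y^n\otimes\gr^FV^\alpha B_{\tilde f}$ over $\Sym T_Y$. Tensor it with $\pi^*\Sym T_X$. This replaces $\Sym T_Y$ by $\Oan_Y[\xi]$ and $\eta_Y$ by $\eta$. The part of degree $p$ has the terms
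\[
\Omega_Y^k(\log E)\bigl(-\lceil\alpha\Delta\rceil\bigr)\,\xi^\nu z^j,\qquad j\geq0,\quad(n-k)+|\nu|+j=p.
\]
Here $\alpha+j=\gamma-r$, where $r=n-k+|\nu|$. Replacing $z^j$ by $\tilde f^{\,j}$ identifies this complex with $\cC$.

Thus \eqref{eq:direct} gives $R\pi_*\cC\simeq\Vt_f^\gamma\,\Omega_X^n[-n]$. Outside $Z$, this isomorphism is the substitution $\xi_i\mapsto\partial_if$. Taking cohomology over $U$ proves the proposition.
\end{proof}

\end{document}
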